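\documentclass[12pt]{amsart}
\usepackage{amsmath,amsthm,amssymb,enumitem,hyperref}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\D}{\mathbb{D}}
\newcommand{\Sone}{\mathbb{S}^{1}}
\newcommand{\eps}{\varepsilon}
\newcommand{\CH}{\mathrm{CH}}
\newcommand{\id}{\mathrm{id}}
\newcommand{\loc}{\mathrm{loc}}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\diam}{diam}
\DeclareMathOperator{\supp}{supp}
\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\im}{Im}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\begin{document}

\title{Non-removable curves, area and Hausdorff dimension}
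\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that a compact planar set is conformally non-removable if and only if some homeomorphism of the sphere, conformal off the set, sends it to a set of positive area. We also prove that every compact set with empty interior is sent to a set of zero area by such a map. This answers two questions of Bishop. It follows that a Jordan curve is determined by its welding, up to M\"obius transformations, exactly when it is removable. Finally, we construct a non-removable curve of Hausdorff dimension $1$ whose images under non-M\"obius maps of this kind all have dimension $2$. So, unlike area, the intermediate dimensions available to flexible curves are not available in general.
\end{abstract}

\maketitle

\section{Introduction}

A Jordan curve $\gamma$ splits the Riemann sphere $\C_\infty$ into two domains. Let $f$ map $\D$ conformally onto one of them, and let $g$ map $\D^*=\C_\infty\setminus\overline\D$ conformally onto the other. Both maps extend homeomorphically to the boundary, and $h=g^{-1}\circ f\colon\Sone\to\Sone$ is called a \emph{conformal welding} of $\gamma$. For a compact set $K$, write $\CH(K)$ for the set of orientation-preserving homeomorphisms of $\C_\infty$ that are conformal off $K$. The set $K$ is \emph{(conformally) removable} if all of these are M\"obius transformations. The curves with welding $h$ are precisely the curves $\phi(\gamma)$ with $\phi\in\CH(\gamma)$, and we ask how large or small they can be.

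Rodriguez \cite[Theorem 1.1]{Rod} studied this for \emph{log-singular} $h$, meaning that $E$ and $h(\Sone\setminus E)$ both have zero logarithmic capacity for some Borel set $E$. These are the weldings of Bishop's flexible curves \cite{Bis94,Bis07}, a special class of non-removable curves. He proved that such an $h$ is the welding of a curve of positive area, and of a curve of any prescribed Hausdorff dimension in $[1,2]$. We settle the question of area for every welding.

\begin{theorem}\label{thm:main}
Let $h$ be a conformal welding of a Jordan curve $\gamma$.
\begin{enumerate}[label=(\roman*)]
\item $h$ is the welding of a curve of positive area if and only if $\gamma$ is not removable.
\item $h$ is the welding of a curve of zero area.
\end{enumerate}
\end{theorem}

Neither part uses that $\gamma$ is a curve. Part (i) is a case of the following theorem, which answers Bishop's question \cite[Question 2]{Bis94} and proves \cite[Conjecture 1.5]{Rod}.

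\begin{theorem}\label{thm:positive}
A compact set $K\subset\C$ is non-removable if and only if there is $\phi\in\CH(K)$ such that $\phi(K)$ has positive area.
\end{theorem}

Part (ii) is a case of the next theorem, which answers \cite[Question 3]{Bis94} and proves \cite[Conjecture 1.8]{Rod}.

\begin{theorem}\label{thm:zero}
Let $K\subset\C$ be compact with empty interior. Then there is $\phi\in\CH(K)$ such that $\phi(K)$ has zero area. One can take $\phi$ arbitrarily close to the identity, uniformly on $\C_\infty$.
\end{theorem}

Kaufman and Wu \cite[Theorem 3]{KW} had shown that some positive area subset of $K$ can be sent to a null set, and they expected the full statement to be false; see the account in \cite{Rod}.

A removable curve is determined by its welding up to M\"obius transformations. The converse is an old conjecture \cite[Conjecture 1.6]{Rod}, whose history is described in \cite{You15}. The difficulty is that a non-M\"obius $\phi\in\CH(\gamma)$ may satisfy $\phi(\gamma)=\gamma$, as in Younsi's example \cite{You18}. Since M\"obius transformations preserve null sets, Theorem \ref{thm:main} proves the conjecture. It also gives the following dichotomy.

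\begin{corollary}\label{cor:welding}
Let $h$ be a conformal welding of $\gamma$. If $\gamma$ is removable, every curve with welding $h$ is a M\"obius image of $\gamma$. Otherwise there are continuum many curves with welding $h$, no two of which are M\"obius images of each other.
\end{corollary}

One might hope that the dimension statement in \cite{Rod} also extends, at least in the form that a non-removable curve $\gamma$ has images of every dimension in $[\dim\gamma,2]$. We show that every intermediate value can be missing.

\begin{theorem}\label{thm:gap}
There is a non-removable Jordan curve $\gamma$ of Hausdorff dimension $1$ such that $\dim\phi(\gamma)=2$ for every non-M\"obius $\phi\in\CH(\gamma)$. Thus the dimensions of the curves that share its welding form the set $\{1,2\}$.
\end{theorem}

Besides \cite{Rod}, the closest work consists of two recent preprints. OpenAI \cite[Theorem 5.1]{OAI} proved that a totally disconnected removable compact set is removable for continuous $W^{1,2}$ functions. Building on this, Ntalampekos \cite[Theorems 1.5 and 1.6]{Nta} showed that the two notions of removability agree for all compact sets, and that every non-removable compact set has a totally disconnected non-removable compact subset. These theorems produce a non-M\"obius map, but they make no assertion about the area or the M\"obius class of the image. We do not use them, and our argument gives another proof of them (Remark \ref{rem:sobolev}).

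\subsection{Outline of the paper}

\textbf{Section \ref{sec:prelim}} collects what we need about quasiconformal maps and conductivities.

Ahlfors and Beurling \cite{AB} found conformal images of a domain whose complements have positive area by averaging the horizontal and the vertical slit maps. We use the same average. The obstacle is that slit maps can open a point into a segment, so they need not be homeomorphisms of the sphere. We replace them by two quasiconformal maps $f^\pm$ associated with a scalar conductivity that is very small on part of a neighborhood of $K$. Scalar conductivities are also used in \cite{OAI}, in a different scheme.

The main new point is the choice of the insulating region, which depends on the unknown maps. Non-removability provides a continuous function $u$ with finite energy off $K$ that is not a Sobolev function. In \textbf{Section \ref{sec:windows}} we attach to the values of $u$, in a rapidly repeating pattern, small balls in $\C^3$ that we call \emph{windows}. The medium insulates at $z$ only if $(z,f^+(z),f^-(z))$ lies in the window attached to $u(z)$. A small disk sees only one window, and this forces equicontinuity. On the other hand, all windows occur in every short range of values of $u$, so the insulation still has a definite effect. Localizing different levels in different places is reminiscent of Kaufman's construction of a non-removable graph \cite{Kau}. The maps are constructed in \textbf{Section \ref{sec:construction}} by a fixed point argument, and in \textbf{Section \ref{sec:positive}} we pass to the limit and prove Theorem \ref{thm:positive}.

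In \textbf{Section \ref{sec:zero}} we prove Theorem \ref{thm:zero} and Corollary \ref{cor:welding}. There a quasiconformal version of the classical circular slit map expands the complement of $K$ near its density points. \textbf{Section \ref{sec:gap}} contains the proof of Theorem \ref{thm:gap}.

\subsection*{Notation}
We write $z=x+iy$, $m$ for Lebesgue measure, and $\dim$ for Hausdorff dimension. The disk with center $p$ and radius $r$ is $\D(p,r)$, and $cD$ is the disk concentric with $D$ and $c$ times as large. The Jacobian of $f$ is $J_f$. For a vector-valued map, $|\nabla f|^2$ is the sum of the squared gradients of its real components. The symbol $\lesssim$ denotes inequality up to a constant factor.

\section{Preliminaries}\label{sec:prelim}

\subsection{Principal maps}

A \emph{principal map} is a quasiconformal homeomorphism $f$ of $\C$ that is conformal near $\infty$ and satisfies $f(z)=z+O(1/z)$ there. The following facts are standard; see \cite[Chapters 2, 4 and 5]{AIM}.

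\begin{proposition}\label{prop:principal}
Let $0\le \kappa<1$.
\begin{enumerate}[label=(\roman*)]
\item A continuous $f\in W^{1,2}_\loc(\C)$ with $f(z)=z+O(1/z)$ and $|f_{\bar z}|\le \kappa\mathbf 1_{\D}|f_z|$ a.e.\ is a principal map. Every measurable $\mu$ with $|\mu|\le \kappa\mathbf 1_{\D}$ is the dilatation of a principal map.
\item If $f$ is as in (i) and $f(z)=z+\sum_{n\ge1} b_nz^{-n}$ on $\D^*$, then $|f|\le2$ on $\overline\D$ and
\[
m(f(\D))=\pi\Big(1-\sum n|b_n|^2\Big),\qquad m\big(f(\D(0,R))\big)\le\pi R^2\quad(R\ge1).
\]
\item For $f$ as in (i), $\|f-\id\|_\infty+\|f_z-1\|_2\to0$ as $\kappa\to0$, uniformly in $f$.
\end{enumerate}
\end{proposition}

We also use Weyl's lemma, and the fact that quasiconformal maps preserve null sets and satisfy $m(f(S))=\int_SJ_f\,dm$.

\subsection{Conductivities}

\begin{lemma}\label{lem:solve}
Let $|\nu|\le \kappa\mathbf 1_\D$ with $\kappa<1$, and let $e\in L^\infty(\C)$. There is a continuous $g\in W^{1,2}_\loc(\C)$ with $\nabla g\in L^2(\C)$, $g(z)=O(1/z)$ and
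\[
g_{\bar z}=\nu\,\overline{(g_z+e)}.
\]
For fixed $\kappa$ and $e$, these solutions are uniformly bounded and equicontinuous, and $\nu\mapsto g$ is continuous for the supremum norms.
\end{lemma}

\begin{proof}
Let $S$ be the Beurling transform, and choose $q>2$ with $\kappa\|S\|_{L^q\to L^q}<1$. The map $\sigma\mapsto\nu\,\overline{(S\sigma+e)}$ is a contraction of $L^q$. Its fixed point is supported in $\overline\D$, is bounded in $L^q$ in terms of $\kappa$ and $e$, and depends continuously on $\nu\in L^\infty$. Let $g$ be its Cauchy transform. The Cauchy transform is bounded from $L^q(\D)$ to the bounded H\"older continuous functions of exponent $1-2/q$.
\end{proof}

If $a>0$ and $\nu=(1-a)/(1+a)$, the equation $P_{\bar z}=\nu\overline{P_z}$ for $P=U+iV$ is equivalent to
\begin{equation}\label{eq:CR}
V_x=-aU_y,\qquad V_y=aU_x .
\end{equation}
In that case $J_P=a|\nabla U|^2=|\nabla V|^2/a$.

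By a \emph{conductivity} we mean a measurable function $a\le1$ that is bounded below by a positive constant and equals $1$ off $\D$. Lemma \ref{lem:solve} with $e=1$ and Proposition \ref{prop:principal} give principal maps $f^+$ and $f^-$ with
\[
f^\pm_{\bar z}=\pm\nu\,\overline{f^\pm_z},\qquad \nu=\frac{1-a}{1+a}.
\]
We call them \emph{the pair of $a$}. The rotation of $\nu$ in the next proof is familiar from the work of Astala and P\"aiv\"arinta \cite{AP}.

\begin{lemma}\label{lem:pair}
Let $f^\pm$ be the pair of a conductivity $a$. Put $F=(f^++f^-)/2$ and $G=(f^+-f^-)/2$.
\begin{enumerate}[label=(\roman*)]
\item Almost everywhere, $|\nabla\im f^+|^2=aJ_{f^+}$, $|\nabla\re f^-|^2=aJ_{f^-}$ and $a|\nabla f^\pm|^2\le2J_{f^\pm}$.
\item $|G(z)-G(z')|<|F(z)-F(z')|$ whenever $z\ne z'$. In particular $F$ is a homeomorphism of $\C$.
\end{enumerate}
\end{lemma}

\begin{proof}
Both $f^+$ and $-if^-$ satisfy \eqref{eq:CR}, and $a\le1$. This gives (i).

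We have $F_{\bar z}=\nu\overline{G_z}$ and $G_{\bar z}=\nu\overline{F_z}$. So for $|\lambda|=1$,
\[
(F+\lambda G)_{\bar z}=\lambda\nu\,\overline{(F+\lambda G)_z},
\]
and $F+\lambda G$ is injective by Proposition \ref{prop:principal}(i). As this holds for all $|\lambda|=1$, the two sides in (ii) are never equal. The set of pairs $z\neq z'$ is connected, and the inequality holds when $z$ is fixed and $z'$ is large. Hence it holds for all pairs. Finally, $F$ extends to a continuous injection of the sphere into itself, which is a homeomorphism.
\end{proof}

\subsection{Non-removable sets}

If $\gamma$ and $\gamma_1$ have the same welding $g^{-1}\circ f=g_1^{-1}\circ f_1$, then $f_1\circ f^{-1}$ and $g_1\circ g^{-1}$ agree on $\gamma$ and define a map in $\CH(\gamma)$ onto $\gamma_1$. Conversely, if $\phi\in\CH(\gamma)$, then $\phi\circ f$ and $\phi\circ g$ give the same welding for $\phi(\gamma)$. So Theorem \ref{thm:main} follows from Theorems \ref{thm:positive} and \ref{thm:zero}.

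\begin{definition}
Let $K\subset\D$ be compact with $m(K)=0$. A \emph{witness} for $K$ is a continuous function $u\colon\C\to\R$ with compact support in $\D$ such that $u\in W^{1,2}(\D\setminus K)$ and
\[
\int_{\D\setminus K}u_x\,dm=1 .
\]
\end{definition}

\begin{lemma}\label{lem:witness}
Let $K\subset\D$ be compact and non-removable, with $m(K)=0$. Then $K$ or $iK$ has a witness.
\end{lemma}

\begin{proof}
Take a non-M\"obius $\phi\in\CH(K)$ fixing $\infty$. Then $\int_{\D\setminus K}|\phi'|^2\,dm\le m(\phi(\D))<\infty$. Since $\phi$ is not holomorphic in $\D$, Weyl's lemma gives $\xi\in C_c^\infty(\D)$ with
\[
\int_{\D\setminus K}(\xi\phi)_{\bar z}\,dm=\int_\D\xi_{\bar z}\,\phi\,dm\ne0 .
\]
So the real or imaginary part of $\xi\phi$ has a partial derivative with non-zero integral over $\D\setminus K$. Rotate if necessary and multiply by a constant.
\end{proof}

\section{Windows}\label{sec:windows}

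In this section and the next, $K\subset\D$ is a compact null set with a witness $u$. Set
\[
\eps=1/30,\qquad \Lambda=1+\max|u|,\qquad Q=\{v\in\C^3\colon|v_1|,|v_2|,|v_3|\le2\}.
\]
For $n=1,2,\dots$ we make the following choices, in this order.

\emph{Windows.} Take finitely many open balls $B_{n,i}\subset\C^3$ of diameter $2^{-n}$ and non-negative functions $p_{n,i}\in C_c^\infty(B_{n,i})$ with $\sum_ip_{n,i}=1$ near $Q$. For the same indices $i$, take pairwise disjoint closed intervals $I_{n,i}\subset(0,1)$. Let $\beta_{n,i}\ge0$ be smooth and $1$-periodic, with mean $1$ and with support in the interior of $I_{n,i}+\Z$. Put
\[
L_n=\prod_{j\le n}\max_i\|\beta_{j,i}\|_\infty\ge1.
\]

\emph{Cutoffs.} Take $\zeta_n\in C_c^\infty(\D)$ with $0\le\zeta_n\le1$, equal to $1$ near $K$ and supported within distance $1/n$ of $K$. By dominated convergence we can make the support so small that
\begin{equation}\label{eq:cutoff}
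L_n\|\nabla u\|_{L^2(\supp\zeta_n\setminus K)}\le\eps2^{-n}.
\end{equation}

\emph{Frequencies.} For a number $\omega_n\geq 1$ to be fixed, and $(t,v)\in\R\times\C^3$, define
\[
P_n(t,v)=\sum_i\beta_{n,i}(\omega_nt)\,p_{n,i}(v),\qquad
\Phi_n=P_1\cdots P_n,\qquad
\Psi_n(t,v)=\int_0^t\Phi_n(s,v)\,ds,
\]
with $\Phi_0=1$ and $\Psi_0(t,v)=t$. Whatever the frequencies are, $0\le\Phi_n\le L_n$ on $\R\times Q$. Write $\Delta_n=\Psi_n-\Psi_{n-1}$.

\begin{lemma}\label{lem:frequency}
If $\omega_n$ is large enough, then on $[-\Lambda,\Lambda]\times Q$,
\begin{equation}\label{eq:frequency}
|\Delta_n|\cdot\|\nabla\zeta_n\|_2\le\eps2^{-n}\qquad\text{and}\qquad|\nabla_v\Delta_n|\le\eps2^{-n}.
\end{equation}
\end{lemma}

\begin{proof}
For $v$ near $Q$,
\[
\Delta_n(t,v)=\sum_ip_{n,i}(v)\int_0^t\Phi_{n-1}(s,v)\big(\beta_{n,i}(\omega_ns)-1\big)\,ds .
\]
The function $\Phi_{n-1}$ is smooth and does not depend on $\omega_n$, and $\beta_{n,i}-1$ has a bounded primitive. One integration by parts shows that $\Delta_n$ and $\nabla_v\Delta_n$ are $O(1/\omega_n)$, uniformly on $[-\Lambda,\Lambda]\times Q$.
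\end{proof}

Fix such an $\omega_n$, and let
\[
T_{n,i}=\{t\in\R\colon\omega_nt\in I_{n,i}+\Z\}.
\]
For fixed $n$, these finitely many closed sets are at positive distance from each other. The support of $P_n$ lies in the interior of $\bigcup_iT_{n,i}\times B_{n,i}$. So there is a continuous $\theta_n\colon\R\times\C^3\to[0,1]$ with
\begin{equation}\label{eq:theta}
\theta_n=1\ \text{ on }\supp P_n,\qquad \theta_n=0\ \text{ off }\bigcup_iT_{n,i}\times B_{n,i}.
\end{equation}

\section{Construction of $f^\pm$}\label{sec:construction}

For $k\ge1$, let $N_k$ be an open neighborhood of $K$ on which $\zeta_1=\dots=\zeta_k=1$. Take $\chi\in C_c^\infty(N_k)$ with $0\le\chi\le1$ and $\chi=1$ near $K$, and a smooth $\tilde u$ with $|\tilde u-u|\le1/k$. Then
\[
u_k=(1-\chi)u+\chi\tilde u
\]
is continuous and belongs to $W^{1,2}(\C)$. It agrees with $u$ off a compact subset of $N_k$, and $|u_k-u|\le1/k$. Choose $\tau_k\in(0,1)$ with
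\begin{equation}\label{eq:tau}
\sqrt{\tau_k}\,L_k\|\nabla u_k\|_2\le\eps .
\end{equation}

\begin{proposition}\label{prop:fixed}
There is a conductivity $a_k$ whose pair $f_k^\pm$ satisfies
\begin{equation}\label{eq:ak}
a_k(z)=1-(1-\tau_k)\,\zeta_k(z)\prod_{n=1}^k\theta_n\big(u_k(z),Y_k(z)\big),
\end{equation}
where $Y_k(z)=(z,f_k^+(z),f_k^-(z))$.
\end{proposition}

\begin{proof}
Let $\mathcal B$ be the closed convex set of pairs $(g^+,g^-)\in C(\overline\D)^2$ with $|g^\pm|\le2$. Given such a pair, define $a$ on $\overline\D$ by the right side of \eqref{eq:ak} with $(z,g^+(z),g^-(z))$ in place of $Y_k(z)$, and set $a=1$ elsewhere. This is a conductivity with $a\ge\tau_k$, and it depends continuously on $(g^+,g^-)$ in the supremum norm. Restrict the pair of $a$ to $\overline\D$. By Proposition \ref{prop:principal}(ii) and Lemma \ref{lem:solve}, this defines a continuous map of $\mathcal B$ into a compact subset of $\mathcal B$. Schauder's theorem gives a fixed point.
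\end{proof}

Note that $Y_k(\overline\D)\subset Q$. Let $V_k=\im f_k^+$ and $X_k=((V_k)_y,-(V_k)_x)$. Lemma \ref{lem:pair}(i) and Proposition \ref{prop:principal}(ii) give
\begin{equation}\label{eq:energy}
\int_\D|X_k|^2\,dm\le\int_\D\frac{|X_k|^2}{a_k}\,dm\le\pi,\qquad\int_\D a_k|\nabla Y_k|^2\,dm\le6\pi .
\end{equation}
The next lemma shows that the insulation has a definite effect. For the identity map the field would be $(1,0)$, and the integral below would tend to $1$.

\begin{lemma}\label{lem:flux}
For every $k$ we have $\big|\int_{\D\setminus N_k}X_k\cdot\nabla u\,dm\big|\le1/2$.
\end{lemma}

\begin{proof}
Below, $\Delta_n$, $\nabla_v\Delta_n$ and $\Phi_n$ are evaluated at $(u_k(z),Y_k(z))$, which lies in $[-\Lambda,\Lambda]\times Q$ for $z\in\D$. The function
\[
w=u_k+\sum_{n=1}^k\zeta_n\Delta_n
\]
belongs to $W^{1,2}$ and has compact support in $\D$. Since $X_k$ is the rotated gradient of a Sobolev function,
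\begin{equation}\label{eq:test}
\int_\D X_k\cdot\nabla w\,dm=0 .
\end{equation}
The chain rule gives $\nabla w=c\nabla u_k+R_1+R_2$, where
\[
c=1+\sum_{n=1}^k\zeta_n(\Phi_n-\Phi_{n-1}),\qquad R_1=\sum_{n=1}^k\Delta_n\nabla\zeta_n,\qquad |R_2|\le\sum_{n=1}^k|\nabla_v\Delta_n|\,|\nabla Y_k| .
\]
By \eqref{eq:frequency}, $\|R_1\|_2\le\eps$ and $|R_2|\le\eps|\nabla Y_k|$. So \eqref{eq:energy} and the Cauchy--Schwarz inequality give
\[
\Big|\int_\D X_k\cdot R_1\Big|\le\sqrt\pi\,\eps,\qquad
\Big|\int_\D X_k\cdot R_2\Big|\le\eps\int_\D\frac{|X_k|}{\sqrt{a_k}}\,\sqrt{a_k}\,|\nabla Y_k|\le\sqrt6\,\pi\eps .
\]

On $N_k$ the sum defining $c$ telescopes, and $c=\Phi_k\in[0,L_k]$. At a point of $N_k$ where $\Phi_k\ne0$, all of $P_1,\dots,P_k$ are non-zero, so $a_k=\tau_k$ by \eqref{eq:theta} and \eqref{eq:ak}. Hence by \eqref{eq:tau},
\[
\Big|\int_{N_k}c\,X_k\cdot\nabla u_k\Big|\le L_k\sqrt{\tau_k}\int_\D\frac{|X_k|}{\sqrt{a_k}}\,|\nabla u_k|\le\sqrt\pi\,\eps .
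\]
On $\D\setminus N_k$ we have $\nabla u_k=\nabla u$ and $|c-1|\le\sum_nL_n\zeta_n$. So by \eqref{eq:cutoff},
\[
\Big|\int_{\D\setminus N_k}(c-1)X_k\cdot\nabla u\Big|\le\sqrt\pi\,\eps .
\]
Inserting these four bounds in \eqref{eq:test} proves the lemma, because $(3\sqrt\pi+\sqrt6\,\pi)/30<1/2$.
\end{proof}

The dilatations of the maps $f_k^\pm$ are not uniformly bounded. The windows make up for this.

\begin{lemma}\label{lem:equi}
The maps $f_k^\pm$, $k\ge1$, are equicontinuous on $\overline\D$.
\end{lemma}

\begin{proof}
Fix $n$. The functions $u_k$ converge uniformly, so they are uniformly equicontinuous. Hence there is $r_n\in(0,1)$ such that, for every $k$ and every $p\in\overline\D$, the set $u_k(\D(p,r_n))$ meets at most one of the sets $T_{n,i}$.

Let $k\ge n$ and $p\in\overline\D$, and let $f$ be $f_k^+$ or $f_k^-$. By \eqref{eq:theta} and \eqref{eq:ak}, there is a single index $i$ such that $Y_k(z)\in B_{n,i}$ whenever $z\in\D(p,r_n)$ and $a_k(z)\ne1$. Projecting this ball, we find a closed disk $D$ of diameter $2^{-n}$ such that $f$ is conformal on the open set
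\[
O=\D(p,r_n)\setminus f^{-1}(D).
\]

Let $\rho<r_n$ and $d=\diam f(\D(p,\rho))$. For $\rho<s<r_n$, the curve $f(\partial\D(p,s))$ has diameter at least $d$. By projecting onto the line through two of its points at distance at least $d$, we see that its part outside $D$ has length at least $d-2^{-n}$. Thus
\[
(d-2^{-n})_+^2\le\Big(\int_{O\cap\partial\D(p,s)}|f'|\,|dz|\Big)^2\le2\pi s\int_{O\cap\partial\D(p,s)}|f'|^2\,|dz| .
\]
Divide by $s$ and integrate. Since $O\subset\D(0,2)$, we get
\[
(d-2^{-n})_+^2\log(r_n/\rho)\le2\pi\, m(f(O))\le8\pi^2 .
\]
So $d\le2^{1-n}$ when $\rho$ is small, uniformly in $p$ and $k\ge n$. The finitely many maps with $k<n$ are uniformly continuous on $\overline\D$, and the lemma follows.
\end{proof}

\section{Positive area images}\label{sec:positive}

\begin{theorem}\label{thm:core}
Let $K\subset\D$ be a compact null set that has a witness. Then there are a compact totally disconnected set $E\subset K$ and a map $F\in\CH(E)$ fixing $\infty$ such that $m(F(E))>0$.
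\end{theorem}

\begin{proof}
We use the maps of Section \ref{sec:construction}. By Lemma \ref{lem:equi}, a subsequence of $(f_k^+,f_k^-)$ converges uniformly on $\overline\D$. By the maximum principle for $f_k^\pm-\id$ on $\D^*$, it converges uniformly on $\C$. The limits $f^\pm$ are continuous and satisfy $f^\pm(z)=z+O(1/z)$. Define $F_k,G_k$ from $f_k^\pm$, and $F,G$ from $f^\pm$, as in Lemma \ref{lem:pair}. Then
\begin{equation}\label{eq:lip}
|G(z)-G(z')|\le|F(z)-F(z')|\qquad(z,z'\in\C).
\end{equation}

\emph{Step 1: $f^+$ is not the identity.} By Lemma \ref{lem:pair}(i) and Proposition \ref{prop:principal}(ii), the functions $\im f_k^+$ and $\re f_k^-$ are bounded in $W^{1,2}_\loc(\C)$. Therefore
\begin{equation}\label{eq:sobolev}
\im f^+\in W^{1,2}_\loc(\C),\qquad \re f^-\in W^{1,2}_\loc(\C),
\end{equation}
and $X_k$ converges weakly in $L^2(\D)$ to $X=(V_y,-V_x)$, where $V=\im f^+$. Since $N_k$ lies within distance $1/k$ of $K$, we have $\mathbf 1_{\D\setminus N_k}\nabla u\to\mathbf 1_{\D\setminus K}\nabla u$ in $L^2$. Lemma \ref{lem:flux} gives
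\[
\Big|\int_{\D\setminus K}X\cdot\nabla u\,dm\Big|\le\frac12 .
\]
If $f^+$ were the identity, then $X=(1,0)$ and this integral would equal $1$.

\emph{Step 2: the set $E$.} Let $D_{n,i}$ be the closure of the projection of $B_{n,i}$ to the first coordinate. Define
\[
Z_n=\bigcup_iT_{n,i}\times D_{n,i},\qquad E=\{z\in K\colon(u(z),z)\in Z_n\text{ for all }n\}.
\]
Each $Z_n$ is closed, so $E$ is compact. If $\sigma\subset E$ is connected, then for each $n$ the connected set $u(\sigma)$ lies in a single $T_{n,i}$. So $\sigma\subset D_{n,i}$ and $\diam\sigma\le2^{-n}$. Hence $E$ is totally disconnected, and in particular $\C\setminus E$ is connected.

Let $z_0\notin E$. If $z_0\notin K$, then $\zeta_k=0$ on a fixed neighborhood of $z_0$ for all large $k$. If $z_0\in K$, then $(u(z_0),z_0)\notin Z_n$ for some $n$, and so $(u_k(z),z)\notin Z_n$ for $z$ in a fixed neighborhood of $z_0$ and all large $k$. In both cases $a_k=1$ on that neighborhood for large $k$. Thus $f^\pm$, $F$ and $G$ are holomorphic on $\C\setminus E$.

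\emph{Step 3: $F$ is injective.} Suppose that $F(p)=F(q)$ with $p\ne q$. By Lemma \ref{lem:pair}(ii), the preimage under $F_k$ of the segment $[F_k(p),F_k(q)]$ is an arc from $p$ to $q$. These arcs are uniformly bounded because $|F_k-\id|\le3$. A subsequence converges in the Hausdorff metric to a continuum $\sigma$ containing $p$ and $q$, and $F$ is constant on $\sigma$. Now $\sigma$ has a point outside $E$, and that point is not isolated in $\sigma$. By the identity theorem $F$ is constant on $\C\setminus E$, which contradicts $F(z)=z+O(1/z)$. So $F$ extends to a continuous injection of the sphere, and $F\in\CH(E)$.

\emph{Step 4: $F(E)$ has positive area.} By \eqref{eq:lip}, the function $G\circ F^{-1}$ is Lipschitz on $\C$. It is holomorphic off $F(E)$ and tends to $0$ at $\infty$. If $m(F(E))=0$, it is entire by Weyl's lemma, and so $G=0$. Then $F=f^+=f^-$, and \eqref{eq:sobolev} gives $F\in W^{1,2}_\loc(\C)$. Since $m(E)=0$, Weyl's lemma shows that $F$ is entire. Hence $f^+=F=\id$, contrary to Step 1.
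\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:positive}]
We may assume that $K\subset\D$. Suppose that $K$ is non-removable. If $m(K)>0$, take $\phi=\id$. Otherwise apply Lemma \ref{lem:witness} and Theorem \ref{thm:core}, noting that $\CH(E)\subset\CH(K)$.

Conversely, suppose that $K$ is removable. The principal map with dilatation $\frac12\mathbf 1_K$ is then M\"obius, so $m(K)=0$. Every $\phi\in\CH(K)$ is M\"obius, so $\phi(K)$ has zero area.
\end{proof}

\begin{remark}\label{rem:sobolev}
Let $K\subset\D$ be a compact null set. Suppose that some continuous function is in $W^{1,2}$ off $K$ but not across $K$. Its gradient off $K$ is then not its distributional gradient, so multiplying it by a suitable test function gives a witness for $K$ or $iK$. Thus Theorem \ref{thm:core} contains the results of \cite{OAI} and \cite{Nta} quoted in the introduction.
\end{remark}

\section{Zero area images}\label{sec:zero}

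We first treat a set that almost fills a disk but misses its center. We shrink the area of the set while hardly moving the exterior of the disk.

\begin{lemma}\label{lem:local}
Let $0<\delta<1$, and let $K\subset\overline\D$ be compact with $0\notin K$ and $m(\D\setminus K)\le\delta$. There is a principal map $f$, conformal off $K$, with $f(z)=z+\sum_{n\ge1} b_nz^{-n}$ on $\D^*$, such that
\[
m(f(K))\le\delta\qquad\text{and}\qquad\sum n|b_n|^2\le24\sqrt\delta .
\]
\end{lemma}

\begin{proof}
For $0<t<1$, let $b=t$ on $K$ and $b=1$ elsewhere. Let $g_t$ be given by Lemma \ref{lem:solve} with $\nu=(b-1)/(b+1)$ and $e=\mathbf 1_K/z$, and put $\varphi=ze^{g_t}$. Then $|\varphi_{\bar z}|=|\nu||\varphi_z|$ and $\varphi(z)=z+c+O(1/z)$ for some $c\in\C$. So $f=\varphi-c$ is a principal map, conformal off $K$. Since $\varphi(0)=0$, we have $|\varphi|\le4$ on $\overline\D$.

Locally off the origin, $\log\varphi=U+iV$ satisfies \eqref{eq:CR} with $a=1/b$. With the notation $\nabla^\perp\xi=(-\xi_y,\xi_x)$, this gives
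\begin{equation}\label{eq:log}
b\nabla V=\nabla^\perp U,\qquad J_\varphi=|\varphi|^2\,b\,|\nabla V|^2,\qquad\big|\nabla|\varphi|\big|^2=bJ_\varphi .
\end{equation}

\emph{The area of $f(K)$.} Let $\Theta=\nabla\arg z=\nabla^\perp\log|z|$ and $w_t=\im g_t$, so that $\nabla V=\Theta+\nabla w_t$. The first identity in \eqref{eq:log} reads
\[
b\nabla w_t-(1-t)\mathbf 1_K\Theta=\nabla^\perp\re g_t .
\]
The right side is orthogonal to every gradient in $L^2(\C)$. Therefore $w_t$ minimizes the convex functional
\[
\mathcal E_t(w)=\int_\C|\nabla w|^2\,dm-(1-t)\int_K|\Theta+\nabla w|^2\,dm
\]
among real functions with $\nabla w\in L^2(\C)$.

Take a radial $\chi\in C_c^\infty(\C\setminus\{0\})$ with $\chi=1$ on $K$. The field $\chi\Theta$ is divergence free, so $\int_\C\chi\Theta\cdot\nabla w\,dm=0$. Hence
\[
\mathcal E_t(w)\ge\mathcal E_0(w)=\int_{\C\setminus K}\big(|\nabla w|^2+2\chi\Theta\cdot\nabla w\big)-\int_K|\Theta|^2\ge-\int_\C|\chi\Theta|^2 .
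\]
Thus the minima are bounded below independently of $t$. Moreover,
\[
\min\mathcal E_{t/2}\le\mathcal E_{t/2}(w_t)=\min\mathcal E_t-\frac t2\int_K|\Theta+\nabla w_t|^2 .
\]
Summing over $t=2^{-j}$, we see that $t\int_K|\Theta+\nabla w_t|^2\to0$ along this sequence. By \eqref{eq:log}, $m(f(K))$ is at most $16$ times this quantity. Fix $t\le\delta$ for which $m(f(K))\le\delta$.

\emph{The coefficients.} By \eqref{eq:log} and the Cauchy--Schwarz inequality,
\[
\alpha:=\int_\D\big|\nabla|\varphi|\big|\,dm\le\big((\delta+\pi t)\,\pi\big)^{1/2}\le4\sqrt\delta .
\]
Choose $s\in(1/2,1)$ such that the oscillation of $|\varphi|$ on $\{|z|=s\}$ is at most $2\alpha$, and let $R$ be the minimum of $|\varphi|$ on that circle. Integrating along radii, we find that the mean of $|\varphi|$ over $\Sone$ is at most $R+2\alpha+\alpha/\pi$. This mean is at least $1$, because $\varphi(z)/z$ is holomorphic in $\D^*$ and equals $1$ at $\infty$. So $R\ge1-3\alpha$.

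The Jordan domain $\varphi(\D(0,s))$ contains $0$ and its boundary misses $\D(0,R)$, so it contains $\D(0,R)$. Hence $m(f(\D))\ge\pi(1-6\alpha)$. Now apply Proposition \ref{prop:principal}(ii).
\end{proof}

\begin{proposition}\label{prop:small}
Let $K\subset\C$ be compact with empty interior, and let $\eps>0$. There is a principal map $\phi\in\CH(K)$ with $\|\phi-\id\|_\infty<\eps$ and $m(\phi(K))<\eps$.
\end{proposition}

\begin{proof}
By scaling we may assume that $K\subset\D$. Fix $\eta\in(0,1)$, and let $\delta$ be small in terms of $\eta$. The Lebesgue density theorem and the Vitali covering theorem give finitely many disks $D_j=\D(z_j,r_j)$ with $r_j<\eta$ such that the disks $(1+\eta)D_j$ have disjoint closures in $\D$ and
\[
m(D_j\setminus K)<\delta r_j^2,\qquad m\Big(K\setminus\bigcup_j(1+\eta)D_j\Big)<\eta .
\]
These conditions survive small changes of the centers. As $K$ has empty interior, we may assume that $z_j\notin K$.

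Rescaling Lemma \ref{lem:local}, we get principal maps $f_j$, conformal off $K\cap\overline{D_j}$, with
\[
m\big(f_j(K\cap\overline{D_j})\big)\le\delta r_j^2,\qquad m(f_j(D_j))\ge\pi(1-24\sqrt\delta)\,r_j^2 .
\]
The bound on the coefficients also shows that, outside $(1+\eta/2)D_j$,
\[
|f_j(z)-z|\le\kappa r_j,\qquad|f_j'(z)-1|\le\kappa,
\]
where $\kappa=\kappa(\eta,\delta)\to0$ as $\delta\to0$.

Take $\chi_j\in C_c^\infty((1+\eta)D_j)$ with $0\le\chi_j\le1$, $\chi_j=1$ on $(1+2\eta/3)D_j$ and $|\nabla\chi_j|\lesssim1/(\eta r_j)$. Put
\[
\psi=\id+\sum_j\chi_j\,(f_j-\id),\qquad A=\bigcup_j\big((1+\eta)D_j\setminus(1+\eta/2)D_j\big).
\]
On $A$ the derivative of $\psi$ differs from the identity by $O(\kappa/\eta)$. So for small $\delta$, the map $\psi$ is a local homeomorphism of the sphere, and hence a homeomorphism. It is quasiconformal, its dilatation is $O(\kappa/\eta)$ on $A$, and its dilatation vanishes a.e.\ off $K\cup A$. It maps each disk $(1+\eta)D_j$ onto itself and fixes all other points, so $\|\psi-\id\|_\infty\le4\eta$. Since $\sum r_j^2\le1$, for small $\delta$ we have
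\[
m(\psi(K))\le\eta+\sum_j\Big(\delta+\pi(1+\eta)^2-\pi(1-24\sqrt\delta)\Big)r_j^2\le12\eta .
\]

Let $H$ be the principal map whose dilatation is that of $\psi^{-1}$ on $\psi(A)$ and is zero elsewhere. Then $\phi=H\circ\psi$ is a principal map that is conformal off $K$. For small $\delta$, Proposition \ref{prop:principal}(iii) gives $\|\phi-\id\|_\infty\le5\eta$ and
\[
m(\phi(K))\le\int_{\psi(K)}|H_z|^2\,dm\le2m(\psi(K))+2\|H_z-1\|_2^2\le25\eta .
\]
It remains to take $\eta<\eps/25$.
\end{proof}

The homeomorphisms of $\C_\infty$, with the topology of uniform convergence, form a Polish space. Let $\mathcal X(K)$ be the closure in this space of the quasiconformal maps in $\CH(K)$. Then $\mathcal X(K)$ is Polish and contains the identity, and $\mathcal X(K)\subset\CH(K)$. So Theorem \ref{thm:zero} follows from the next statement.

\begin{theorem}\label{thm:generic}
If $K$ is compact with empty interior, then the maps $\phi\in\mathcal X(K)$ for which $\phi(K)$ has zero area form a dense $G_\delta$ subset of $\mathcal X(K)$.
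\end{theorem}

\begin{proof}
Let $\mathcal U_n$ be the set of $\phi\in\mathcal X(K)$ such that $\phi(K)$ has spherical area less than $1/n$. If $\phi\in\mathcal U_n$, some neighborhood of $\phi(K)$ also has area less than $1/n$. So $\mathcal U_n$ is open.

Let $\phi\in\CH(K)$ be quasiconformal. After a rotation of the sphere, Proposition \ref{prop:small} applies to $\phi(K)$. Composing $\phi$ with the resulting maps gives elements of $\mathcal U_n$ arbitrarily close to $\phi$. So $\mathcal U_n$ is dense, and Baire's theorem finishes the proof.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:welding}]
The removable case is immediate. Otherwise, Theorem \ref{thm:positive} gives a curve $\Gamma$ of positive area with welding $h$. In $\mathcal X=\mathcal X(\Gamma)$, the set $\mathcal X_0$ of maps sending $\Gamma$ to a null set is dense by Theorem \ref{thm:generic}. Its complement $\mathcal X_+$ is also dense, since it contains the quasiconformal maps. In particular $\mathcal X$ has no isolated points.

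For a compact set $\mathcal M$ of M\"obius transformations, the set
\[
\{(\phi,\psi)\in\mathcal X^2\colon\psi(\Gamma)=M(\phi(\Gamma))\text{ for some }M\in\mathcal M\}
\]
is closed and misses $\mathcal X_0\times\mathcal X_+$, so it is nowhere dense. The M\"obius group is $\sigma$-compact, so M\"obius equivalence of the images is a meager relation on $\mathcal X$. By Mycielski's theorem \cite[Theorem 19.1]{Kec}, a meager relation on a non-empty Polish space without isolated points admits a Cantor set of pairwise unrelated points. The corresponding curves $\phi(\Gamma)$ all have welding $h$.
\end{proof}

\section{A curve with no intermediate dimensions}\label{sec:gap}

Our example contains the product of a thin Cantor set and a thick one. Wu \cite{Wu} proved that sufficiently thick products of this type are non-removable. Here we choose the gaps so that the product is only barely non-removable.

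Let $\delta_n=4^{-n^2}$. Starting from $[0,1]$, replace each interval of generation $n$ by the two subintervals of length $\delta_{n+1}$ at its ends. Let $A$ be the resulting Cantor set, and let $\mu$ be the measure on $A$ giving mass $2^{-n}$ to each interval of generation $n$. Put
\[
M_n=\lceil2^n/n^3\rceil,\qquad S_n=\{j/M_n\colon j=0,\dots,M_n\},
\]
and fix $n_0\ge1$ with $\sum_{n\ge n_0}2\delta_n(M_n+1)<1$. Define
\[
\rho(y)=\max_{n\ge n_0}\big(\delta_n-\dist(y,S_n)\big)_+,\qquad B=\{y\in[0,1]\colon\rho(y)=0\}.
\]
The function $\rho$ is $1$-Lipschitz, and $B\subset(0,1)$ is compact, has positive length $|B|$ and has empty interior. So
\[
K=A\times B
\]
is compact and totally disconnected. It is covered by $O(2^n/\delta_n)$ squares of side $\delta_n$, and therefore $\dim K\le1$.

\begin{lemma}\label{lem:nonremovable}
The set $K$ is non-removable.
\end{lemma}

\begin{proof}
Let $c(x)=\mu((-\infty,x])$. Fix $\eta\in C_c^\infty(-1,1)$ with integral $1$, and for $r\ge0$ put $v(x,r)=\int c(x-rs)\eta(s)\,ds$. For $r>0$ we have $|\nabla v(x,r)|\lesssim\mu([x-r,x+r])/r$. If $\delta_{k+1}<r\le\delta_k$, then $\mu([x-r,x+r])\le4\cdot2^{-k}$, while $\int\mu([x-r,x+r])\,dx=2r$. Hence
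\[
e(r):=\int_\R|\nabla v(x,r)|^2\,dx\lesssim\frac{2^{-k}}r,\qquad
\int_0^{\delta_n}e(r)\,dr\lesssim\sum_{k\ge n}k2^{-k}\lesssim n2^{-n}.
\]

The function $u(x,y)=v(x,\rho(y))$ is continuous. In the strip $\R\times(0,1)$, it is locally Lipschitz where $y\notin B$ and locally constant near the points with $y\in B$ and $x\notin A$. Whenever $\rho(y)>0$, we have $\rho(y)=\delta_n-|y-y_0|$ for some $n\geq n_0$ and $y_0\in S_n$. So the energy of $u$ off $K$ in this strip is at most
\[
\sum_{n\ge n_0}2(M_n+1)\int_0^{\delta_n}e(r)\,dr\lesssim\sum_n n^{-2}<\infty .
\]
Take $\xi\in C_c^\infty(\R\times(0,1))$ with $\xi=1$ near $K$. Off $K$, the integral of $(\xi u)_x$ along the line at height $y$ is $0$ if $y\notin B$, and is $\int\xi_xc\,dx=-1$ if $y\in B$. So
\[
\int_{\C\setminus K}(\xi u)_x\,dm=-|B|\ne0 .
\]
After a dilation, a multiple of $\xi u$ is a witness. Theorem \ref{thm:core} gives a map in $\CH(K)$ that sends the null set $K$ to a set of positive area.
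\end{proof}

\begin{lemma}\label{lem:markers}
For each $n\ge n_0$ there is a set $W_n\subset\C$ with $\#W_n\lesssim4^n$ such that every $z\in[-1,2]\times S_n$ satisfies $|z-p|\le\frac12\dist(z,K)$ for some $p\in W_n$.
\end{lemma}

\begin{proof}
Let $d(x)=\max(\delta_n,\dist(x,A))$. This function is $1$-Lipschitz, and $\dist(x+iy,K)\ge d(x)$ for $y\in S_n$. Each of the $2^n$ intervals of generation $n$ contributes at most $1$ to $\int_{-1}^2dx/d(x)$. Each of the $2^n+1$ complementary intervals in $[-1,2]$ contributes $O(n^2)$. So this integral is $O(n^22^n)$.

Put $x_0=-1$ and $x_{j+1}=x_j+d(x_j)/3$. For $x\in[x_j,x_{j+1}]$ we have $|x-x_j|\le d(x)/2$, and the integral of $1/d$ over this interval is at least $1/4$. So only $O(n^22^n)$ of the $x_j$ lie in $[-1,2]$. Let $W_n$ be the product of these points with $S_n$. Since $\#S_n\lesssim2^n/n^3$, we have $\#W_n\lesssim 4^n$.
\end{proof}

As is usual in removability theorems (see \cite{JS}), we now show absolute continuity on almost every line.

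\begin{proposition}\label{prop:rigid}
If $\phi\in\CH(K)$ and $\dim\phi(K)<2$, then $\phi$ is M\"obius.
\end{proposition}

\begin{proof}
We may assume that $\phi(\infty)=\infty$. Let $\mathcal Q_r$ be the family of closed dyadic squares of side $r$ that meet $\phi(K)$. We only consider $r$ so small that $\phi^{-1}(Q)\subset[-1,2]\times\R$ for all $Q\in\mathcal Q_r$. Let $I(Q)$ be the set of $y\in[0,1]$ such that the line $\ell_y=\R\times\{y\}$ meets $\phi^{-1}(Q)$. As $\phi^{-1}(Q)$ is a continuum, $I(Q)$ is an interval.

Suppose that $|I(Q)|\ge1/M_n$ with $n\geq n_0$. Then $\phi^{-1}(Q)$ contains a point $z\in[-1,2]\times S_n$. Take $p\in W_n$ as in Lemma \ref{lem:markers}, and let $d=\dist(z,K)$. Koebe's growth and one-quarter theorems on $\D(z,d)$ give
\[
|\phi(p)-\phi(z)|\le2d\,|\phi'(z)|\le8\dist(\phi(z),\phi(K))\le8\sqrt2\,r .
\]
A given $p$ can therefore serve only a bounded number of squares of side $r$. So
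\[
\#\{Q\in\mathcal Q_r\colon|I(Q)|\ge1/M_n\}\lesssim4^n,
\]
uniformly in $r$. Group the squares according to the least $n\ge n_0$ with $|I(Q)|\ge1/M_n$. Since $1/M_n\le n^32^{-n}$, we find for every $q>2$ that
\begin{equation}\label{eq:count}
\sum_{Q\in\mathcal Q_r}|I(Q)|^q\lesssim4^{n_0}+\sum_{n\ge n_0}4^{n+1}(n^32^{-n})^q=:C_q<\infty ,
\end{equation}
uniformly in $r$.

Choose $s,q'$ with $\max(1,\dim\phi(K))<s<q'<2$, and let $q>2$ be the exponent conjugate to $q'$. For small $\eps>0$, cover $\phi(K)$ by distinct squares $Q_j\in\mathcal Q_{r_j}$ with $r_j\le\eps$ and $\sum r_j^s\le1$. Apply H\"older's inequality and \eqref{eq:count} to each dyadic size $r$ separately:
\[
\int_0^1\sum_{j\colon y\in I(Q_j)}r_j\,dy=\sum_jr_j|I(Q_j)|\lesssim\sum_{r\le\eps}\Big(\sum_{j\colon r_j=r}r^{q'}\Big)^{1/q'}\le\sum_{r\le\eps}r^{1-s/q'} .
\]
The right side tends to $0$ with $\eps$. The squares with $y\in I(Q_j)$ cover $\phi(K\cap\ell_y)$. By Fatou's lemma, $\phi(K\cap\ell_y)$ has zero length for almost every $y$.

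Also, $\phi'$ is square integrable off $K$ on bounded sets, so it is locally integrable along almost every $\ell_y$. On a line with both properties,
\[
|\phi(z)-\phi(z')|\le\int_{[z,z']\setminus K}|\phi'|\,|dz|,
\]
so $\phi$ is locally absolutely continuous there. Almost every vertical line misses $K$. Hence $\phi\in W^{1,2}_\loc(\C)$ with $\phi_{\bar z}=0$ a.e., and $\phi$ is M\"obius by Weyl's lemma.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:gap}]
Every compact totally disconnected planar set lies on a Jordan arc \cite{MK}, and hence on a Jordan curve. So there is a Jordan domain $\Omega$ with $K\subset\partial\Omega$. Let $f\colon\overline\D\to\overline\Omega$ be an extended Riemann map, and let $\gamma$ be the image under $f$ of the boundary of the convex hull of $f^{-1}(K)$. Then $\gamma$ is a Jordan curve containing $K$. The set $\gamma\setminus K$ is a countable union of images of open chords, and near each of its points $\gamma$ is an analytic arc. Hence $\dim\gamma=1$, and $\CH(\gamma)=\CH(K)$ by Morera's theorem.

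By Lemma \ref{lem:nonremovable}, $\gamma$ is non-removable. By Proposition \ref{prop:rigid}, every non-M\"obius $\phi\in\CH(\gamma)$ satisfies $\dim\phi(\gamma)\ge\dim\phi(K)=2$.
\end{proof}

\end{document}
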